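\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Spin(7) manifolds with a cylindrical tangent cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

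\begin{abstract}
Let $\mathbf C$ be the Bryant--Salamon cone over $S^3\times S^3$, which has holonomy $\mathrm G_2$. We prove that $\R\times\mathbf C$ is the tangent cone of metrics with holonomy $\Spin(7)$, both at infinity and at an isolated singular point. The complete examples live on $\R^8$, on the negative spinor bundle of $S^4$, and on the plumbings of two and of three copies of this bundle. Each of the last three manifolds carries uncountably many of them, up to scale. The metrics have cohomogeneity two, and they come from a scalar elliptic equation on an immersed polygon.
\end{abstract}
\maketitle

\section{Introduction}

The first complete metrics with holonomy $\mathrm G_2$ and $\Spin(7)$ were found by Bryant and Salamon in 1989 \cite{BS}. They are asymptotic to cones with smooth link. Further complete $\Spin(7)$ metrics have since been constructed by, among others, Cveti\v c--Gibbons--L\"u--Pope \cite{CGLP}, Foscolo \cite{Fos} and Lehmann \cite{Leh}. Those among them with Euclidean volume growth are again asymptotically conical.

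By Cheeger and Colding \cite{CC}, a complete Ricci-flat manifold with Euclidean volume growth always has metric cones as its limits at infinity, but their links can be singular. The simplest such cones are the cylindrical ones, i.e.\ the products of a Euclidean space and a non-flat cone. Li \cite{Li}, Conlon--Rochon \cite{CR} and Sz\'ekelyhidi \cite{Sze} showed that they occur in Calabi--Yau geometry, even on $\C^n$; see \cite{CCR} for recent developments. Cylindrical cones also appear at isolated Calabi--Yau singularities, by work of Hein--Naber and Sz\'ekelyhidi (see \cite{Sze}). All these constructions use the complex Monge--Amp\`ere equation.

It is natural to ask whether the same happens for exceptional holonomy. The basic case is the inclusion $\mathrm G_2\subset\Spin(7)$: \emph{can the product of a line and a cone with holonomy $\mathrm G_2$ be the tangent cone of a metric with holonomy $\Spin(7)$, at infinity or at an isolated singularity?} We know of no previous example of either kind, and we construct both.

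We work with the cone $\mathbf C$ over $S^3\times S^3$. It has three Bryant--Salamon resolutions, which are related by the flop of Atiyah--Maldacena--Vafa and Atiyah--Witten \cite{AMV,AW}. Along the singular line of $\R\times\mathbf C$, we pass $k$ times from one resolution to the next, in cyclic order. The closest earlier idea is that of Foscolo and Haskins \cite{FH}, who desingularized a sine-cone by different resolutions of the conifold to obtain nearly K\"ahler manifolds.

The main observation is that, under the symmetry group $\Sp(1)^3$ of $\mathbf C$, the torsion-free condition is a single equation for a function $T$ of a complex variable $F$. These are potentials for components of the Cayley form, in the spirit of the multi-moment maps of \cite{MS}. The orbit space becomes a polygon with $k$ vertices, and $T$ vanishes on its boundary. However, the equation only makes sense when $\nabla T$ lies outside a deltoid, which is not a convex condition. We enforce it through a nodal domain argument of the type introduced by Rad\'o for minimal surfaces \cite{Rad}.

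\subsection*{Summary of results and organization of the paper}
Section \ref{S2} collects the tools we need. In Section \ref{S3}, we derive the scalar equation, describe its explicit solutions and state the interior estimates. In Section \ref{S4}, we solve it on the polygon. In Section \ref{S5}, we extend the metric across the singular orbits and identify its tangent cone.

The outcome depends on $k$. For $k\le4$, we obtain complete metrics with $k-1$ free parameters, on a manifold with fourth Betti number $k-1$ (Theorem \ref{ThmA}). For $k\ge5$, we let all the vertices coincide, and we obtain an isolated singularity (Theorem \ref{ThmB}). Two appendices contain a computation and the proof of the interior estimates.

\section{Preliminaries}\label{S2}

\subsection{Spin(7) manifolds}
A complex coframe $\vartheta_0,\dots,\vartheta_3$ on an $8$-manifold defines the $\Spin(7)$-structure
\begin{equation}\label{cayley}
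\Phi=\frac12\Big(\frac i2\sum\vartheta_j\wedge\bar\vartheta_j\Big)^2+\Re(\vartheta_0\wedge\vartheta_1\wedge\vartheta_2\wedge\vartheta_3),
\end{equation}
with metric $g=\sum|\vartheta_j|^2$. If $d\Phi=0$, then $\Phi$ is parallel, $g$ is Ricci-flat and real analytic, and the holonomy is contained in $\Spin(7)$ \cite{Joy}. Tangent cones are understood in the pointed Gromov--Hausdorff sense. We write $f\lesssim f'$ for $f\le Cf'$, and $f\asymp f'$ if also $f'\lesssim f$.

\subsection{Removable singularities}
The following two facts are standard.

\begin{lemma}\label{rem1}
A metric of class $C^{0,\alpha}\cap W^{1,2}$ on a ball of $\R^8$, which is smooth and Ricci-flat outside $\R^4$, is smooth in harmonic coordinates.
\end{lemma}
\begin{proof}
Harmonic coordinates exist and are of class $C^{1,\alpha}\cap W^{2,2}$, so the metric keeps its regularity in them. Outside a set of zero capacity, it solves the usual elliptic system $\Delta_g g_{ij}=O(|\partial g|^2)$. Hence, it is a continuous weak solution of this system, and such solutions are smooth.
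\end{proof}

\begin{lemma}\label{rem2}
Let $g$ be a Ricci-flat metric on a punctured ball of $\R^8$ which is uniformly equivalent to the Euclidean metric and has $|\Rm|=o(|x|^{-2})$. Then, $g$ extends smoothly across the puncture in suitable coordinates.
\end{lemma}
\begin{proof}
The function $f=|\Rm|$ is in $W^{1,2}$, because $|\nabla\Rm|=O(|x|^{-3})$, and $\Delta f\ge-o(|x|^{-2})f$. We test this inequality with $\chi^2f\min(f,L)^2$, where $\chi$ is a cut-off function with small support, and we absorb the right-hand side by Hardy's inequality. Letting $L\to\infty$ gives $f\in L^4$. By \cite[Theorem 5.1]{BKN}, an isolated singularity of an Einstein $n$-manifold with connected punctured neighbourhoods, curvature in $L^{n/2}$, a Euclidean volume bound and a Sobolev inequality is an orbifold point. Here the orbifold group is trivial.
\end{proof}

In both cases a parallel form extends as well, since the removed set has codimension at least $3$.

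\subsection{Elliptic equations in the plane}
Consider a linear, uniformly elliptic equation in two variables with bounded coefficients. Bounded solutions satisfy interior $C^{1,\alpha}$ estimates \cite[Chapter 12]{GT}. If the leading coefficients are Lipschitz, we also have the theorem of Hartman and Wintner \cite{HW}: unique continuation holds, and a non-zero solution which vanishes at a point together with its gradient has alternating signs on at least four sectors around that point.

\section{The Spin(7)-structures invariant under $\Sp(1)^3$}\label{S3}

\subsection{The choice of coframe}
We regard $S^3\times S^3$ as the quotient of $\Sp(1)^3$ by the diagonal. Let $\theta^0,\theta^1,\theta^2$ be the left-invariant coframes of the three factors, with $d\theta_i=\theta_j\wedge\theta_l$ for $(i,j,l)$ cyclic. Put $\kappa=e^{2\pi i/3}$ and
\[
a_i=\tfrac13(\theta^0_i+\kappa\theta^1_i+\kappa^2\theta^2_i).
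\]
Then, $da_i=\bar a_j\wedge\bar a_l$, up to connection terms which do not contribute to the derivatives of invariant forms. Hence, the invariant forms
\[
\omega=\frac i2\sum a_i\wedge\bar a_i,\qquad\Omega=a_1\wedge a_2\wedge a_3,\qquad\Sigma=\sum a_j\wedge a_l\wedge\bar a_i
\]
satisfy
\begin{equation}\label{NK}
d\omega=3\Im\Omega,\qquad d\Omega=2\omega^2,\qquad d\Sigma=0.
\end{equation}
This is the homogeneous nearly K\"ahler structure. The cone $\mathbf C$ has metric $dr^2+r^2\sum|a_i|^2$ and holonomy $\mathrm G_2$ \cite{BS}.

\subsection{The torsion-free condition}
We identify plane vectors with complex numbers. For $0<|w|<1$, let
\[
Z=w+\frac1{\bar w},\qquad P=Z+\frac{\bar Z}Z,\qquad Y=Z-\frac{\bar Z}Z.
\]
On $\{|Z|\ge2\}$, the map $Z\mapsto\bar Z/Z$ strictly decreases distances. Hence, $w\mapsto P$ is a diffeomorphism onto the exterior $\cU$ of a deltoid, whose cusps are the points $3\kappa^j$.

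Let $T>0$ be a function on a surface $B$ with a local diffeomorphism $F:B\to\C$, and assume that its Euclidean gradient lies in $\cU$. The equation $P=\nabla T$ defines $w$, $Z$ and $Y$ as functions on $B$. We set
\[
h=2\sqrt T,\qquad\lambda^2=\frac h{1-|w|^2},\qquad A=\frac{dF+\bar w\,d\bar F}{w(1-|w|^2)},
\]
and we define $\Phi$ on $B\times S^3\times S^3$ by \eqref{cayley}, with
\[
\vartheta_0=\lambda^{-3}A,\qquad\vartheta_i=\lambda(a_i-w\bar a_i).
\]
We write $g_B=|\vartheta_0|^2$. Multiplying $F$ and $T$ by $c^4$ multiplies lengths by $c$, and rotating $F$ by $\kappa$ amounts to a cyclic permutation of the factors.

\begin{proposition}\label{reduction}
The form $\Phi$ is closed if and only if
\begin{equation}\label{PDE}
\cL T:=\dv Y-\frac{3(|Z|^2-4)}{4T}=0.
\end{equation}
\end{proposition}
\begin{proof}
The definition of $A$ gives
\begin{equation}\label{potentials}
dF=wA-\bar w^2\bar A,\qquad dT+i\sigma=A-\bar w^3\bar A,
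\end{equation}
where $\sigma=\Im(\bar Y\,dF)$. The product of the three forms $a_i-w\bar a_i$ is $\Omega-w\Sigma+w^2\bar\Sigma-w^3\bar\Omega$. Therefore,
\[
\Phi=h\,\mathrm{vol}_B\wedge\omega+2T\omega^2+dT\wedge\Re\Omega-\sigma\wedge\Im\Omega-\Re(dF\wedge\Sigma).
\]
By \eqref{NK}, we have $d\Phi=(3h\,\mathrm{vol}_B-d\sigma)\wedge\Im\Omega$. With respect to the Euclidean area form, $d\sigma$ has density $\dv Y$, and $3h\,\mathrm{vol}_B$ has density
\[
\frac{3h}{\lambda^6|w|^2(1-|w|^2)}=\frac{3(1-|w|^2)^2}{4T|w|^2}=\frac{3(|Z|^2-4)}{4T}.\qedhere
\]
\end{proof}

We write
\[
\cL T=\mathsf a(\nabla T):\nabla^2T-\mathsf b(\nabla T)/T,\qquad \mathsf b=\tfrac34(|Z|^2-4).
\]
In Appendix \ref{AppA}, we check that $\mathsf a$ is positive definite, that $\mathsf a(P)(P,P)\ge1$, and that $\mathsf a=\mathrm{Id}+O(|P|^{-1})$ at infinity. Consequently, as long as $\nabla T$ stays away from the deltoid, $U=T^{1/4}$ satisfies
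\begin{equation}\label{Ueq}
\frac{\cL T}{4U^3}=\mathsf a:\nabla^2U+O\Big(\frac{|\nabla U|}T\Big).
\end{equation}
In the limit of large gradient, $w$ vanishes, $U$ is harmonic, and $g$ is the metric of $\R\times\mathbf C$ with $r=\sqrt2\,U$.

\subsection{The flat solution and a family of barriers}
For $m\ge2$, let
\[
H_m(F)=-m\Re F+\sqrt{(m-1)^2(\Re F)^2+(m+1)^2(\Im F)^2},
\]
and let $\mathcal S=\{|\arg F|>\pi/6\}$, a sector of angle $5\pi/3$. The function $H_2$ is positive on $\mathcal S$ and vanishes on its sides. If $m>2$, then $H_m$ is positive on $\overline{\mathcal S}\setminus\{0\}$. For $m\ge3$, we have $H_m\asymp m|F|$ there.

\begin{lemma}\label{Hm}
Where $H_m>0$, we have $\nabla H_m\in\cU$. Moreover, $\cL H_2=0$, and $\cL H_m<0$ for $m>2$.
\end{lemma}
\begin{proof}
$H_m$ is the support function of the ellipse $P(\psi)=-m(1+e^{i\psi})+e^{-i\psi}$, which has outer normal $n=-me^{i\psi}-e^{-i\psi}$. It is positive when
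\[
P\cdot n=m(m+1)\cos\psi+m^2-1>0.
\]
In this case, $Z=-m(1+e^{i\psi})$ satisfies $|Z|^2>2m\ge4$, and $\bar Z/Z=e^{-i\psi}$. Differentiating $P'\cdot F=0$ gives $\nabla\psi=-P'/(P''\cdot F)$. Since $Y'\cdot P'=m^2-1=-P''\cdot n$, we find $H_m\dv Y=P\cdot n$, and so
\[
H_m\cL H_m=-\tfrac12(m-2)(m+2+m\cos\psi).\qedhere
\]
\end{proof}

For $m=2$, the point $w$ runs along the hyperbolic geodesic from $\kappa$ to $\kappa^2$. This solution is the flat space $\R^8=\mathbb H\oplus\mathbb H$, with the action of $\Sp(1)^3$ through $\Spin(7)$. Indeed, on the principal part, the flat structure has a coframe of the above form for some $w$ and $A$, and its closedness gives \eqref{potentials}. The orbits are products of round spheres, which places $w$ on the geodesic. Finally, $F$ and $T$ are homogeneous of the same degree, so $T$ is the support function of the arc traced by its gradient.

\begin{remark}
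The solutions depending only on $\Re F$, with $Z>2$, are given by $T=c(Z-2)(Z+2)^{1/3}$. They are the products of a line with a Bryant--Salamon resolution of $\mathbf C$. The three cusps thus correspond to the three resolutions.
\end{remark}

\subsection{Admissible solutions}
Let $\cN\subset\cU$ be the set of those $P$ for which $w$ lies in the closed ideal triangle with vertices $1,\kappa,\kappa^2$. Equivalently, $|Z+2\kappa^j|\ge2$ for all $j$. Its boundary $\partial\cN$ is a Jordan curve, made of the three cusps and of the gradient images of the three rotated copies of $H_2$. The interior of $\cN$ is the unbounded side of this curve.

\begin{definition}
A positive solution of \eqref{PDE} is \emph{admissible} if $\nabla T\in\cN$.
\end{definition}

For an admissible solution, we set
\[
\eta=\max_j\frac{1-|w|^2}{|\kappa^j-w|^2}\asymp\frac1{1-|w|},\qquad\hat g=|d\log T|^2_{g_B}\,g_B=\frac{|1-w^3|^2}{T^2}|A|^2.
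\]
The equation is uniformly elliptic where $\eta$ is bounded. Near $w=1$, we use the coordinate
\[
\tau=i\,\frac{1+w}{1-w}=\xi+i\eta,
\]
in which the triangle lies in the strip $|\xi|\le1/\sqrt3$. The other vertices are treated by symmetry.

\begin{proposition}\label{interior}
Let $T$ be admissible. Let $z$ be a point with $\eta\ge10$, such that every divergent path from $z$ along which $\log T$ is bounded has Euclidean length at least $r_0$. Put $\rho^{-1}=1+T\eta/r_0$ at $z$. Then, on a $\hat g$-ball of radius $\asymp\rho$ around $z$,
\begin{equation}\label{tauest}
|\nabla^j\tau|_{\hat g}\le C_j(\eta\rho+1)\rho^{-j},\qquad j\ge1.
\end{equation}
Moreover, the Euclidean gradient of $\log\eta$ at $z$ is $O(1/T+1/r_0)$.
\end{proposition}

We postpone the proof to Appendix \ref{AppB}.

\begin{corollary}\label{compact}
Let $T_j$ be admissible solutions on a connected open set, and let $\Lambda_j\ge1$ be constants such that $\log(T_j/\Lambda_j)$ is locally uniformly bounded. Along a subsequence, one of the following holds.
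\begin{enumerate}
\item The gradients $\nabla T_j$ converge locally uniformly to a cusp.
\item The functions $\eta_j$ are locally uniformly bounded, and $(T_j/\Lambda_j)^{1/4}$ converges in $C^1_{\mathrm{loc}}$.
\end{enumerate}
In the second case, if $\Lambda_j=1$, then $T_j$ converges smoothly to an admissible solution. If $\Lambda_j\to\infty$, then the limit of $(T_j/\Lambda_j)^{1/4}$ is harmonic, and the convergence is smooth away from its critical points.
\end{corollary}
\begin{proof}
By Proposition \ref{interior}, $\log\eta_j$ has locally bounded oscillation, which gives the alternative. If $\eta_j$ is bounded, then \eqref{Ueq} gives $C^{1,\alpha}$ estimates, and Schauder theory gives the smooth convergence. If $\Lambda_j\to\infty$, the complex derivative of the limit is continuous, and holomorphic away from its zeros. By Rad\'o's theorem, it is holomorphic.
\end{proof}

\section{The Dirichlet problem on the polygon}\label{S4}

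\subsection{The polygon}
Fix $k\ge1$ and $\ell_1,\dots,\ell_{k-1}\ge0$. Consider a broken line with consecutive edges $e_0,\dots,e_k$, where $e_0$ and $e_k$ are rays, $e_j$ has length $\ell_j$ for $0<j<k$, and $e_j$ has direction $i\kappa^j$. We glue the half-strips $e_j+\R_+\kappa^j$ by inserting a sector of angle $2\pi/3$ at each vertex. The result is a simply connected flat surface $\cD$, with an immersion $F:\cD\to\C$. The edge $e_j$ has inner normal $\kappa^j$, and the total angle at infinity is $\pi(1+3\beta)$, where
\[
\beta=2k/9.
\]

At each vertex, a rotated copy of $\mathcal S$ embeds in $\cD$. Let $T_0$ be the maximum of the corresponding $k$ copies of $H_2$, each extended by zero. It is a $4$-Lipschitz subsolution, and $T_0\asymp\dist(\cdot,\partial\cD)$. Over each edge, it is at least three times the distance to that edge.

We consider two cases, and in each we choose a holomorphic coordinate $\zeta$. We write $R=|\zeta|$ and $F'=dF/d\zeta$.

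\smallskip\noindent\emph{The complete case:} $k\le4$, so that $\beta<1$, and all $\ell_j>0$. Moving every edge slightly outwards gives a polygon $\cD'\supset\overline\cD$ of the same kind. Let $\zeta:\cD'\to\{\Re\zeta>1\}$ be its Schwarz--Christoffel coordinate, normalized by $|F'|/R^{3\beta}\to1$ at infinity. On $\partial\cD$, we have $\Re\zeta\le C_1$ for some constant $C_1$.

\smallskip\noindent\emph{The singular case:} $k\ge5$, so that $\beta>1$, and all $\ell_j=0$. Now $\cD$ is a sector. We take $\zeta:\cD\to\{\Re\zeta>0\}$ with $|F'|=R^{3\beta}$, and we put $C_1=0$. We only work on $\{R\le R_0\}$, for a small $R_0$.

\smallskip
In both cases, $|F'|\asymp R^{3\beta}$ and $|F''|\lesssim R^{3\beta-1}$. By \emph{the end} we mean $R\to\infty$ in the first case and $R\to0$ in the second. Thus, $R^\beta/R\to0$ at the end.

\subsection{The barriers at the end}
Let $c_\pm=1$ in the complete case and $c_\pm=2^{\pm1}$ in the singular case. We choose large constants $A_1\ll A_2\ll L$, in this order, and then $R_0$. As $\beta$ is not an odd integer, we can set
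\[
V_\pm=\Re\zeta\pm L\,\frac{\Re\zeta^\beta}{\cos(\pi\beta/2)},\qquad U_\pm=c_\pm\Big(V_\pm\mp A_1\frac{R^{3\beta}}{V_\pm^2}\Big).
\]
We have $V_+\ge A_2R^\beta$ everywhere. Let $T_+=U_+^4$. Let $T_-=\max(T_0,U_-^4)$ where $V_-\ge A_2R^\beta$, and $T_-=T_0$ elsewhere.

\begin{lemma}\label{barriers}
The function $T_+$ is a supersolution, and $T_-$ is a continuous subsolution. Where they are used, $U_\pm^4$ have large gradient. Moreover,
\begin{equation}\label{sandwich}
c_-\Re\zeta-CR^\beta\le T_-^{1/4}\le T_+^{1/4}\le c_+\Re\zeta+CR^\beta.
\end{equation}
\end{lemma}
\begin{proof}
In this proof, derivatives are taken in $\zeta$, and the implicit constants are independent of $A_1$, $A_2$ and $L$. Where $V=V_\pm\ge A_2R^\beta$, we have
\[
|\nabla V|\gtrsim1,\qquad V\lesssim R|\nabla V|,\qquad|\nabla^2V|\lesssim|\nabla V|/R.
\]
In the singular case, this holds because $LR^{\beta-1}$ is small. In the complete case, it holds for $V_+$ because $|\arg\zeta^{\beta-1}|\le(1-\beta)\pi/2$. It holds for $V_-$ because $V_->0$ forces $LR^{\beta-1}<\cos(\pi\beta/2)$.

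Since $A_1\ll A_2$, we have $U_\pm\asymp V$ and $|\nabla U_\pm|\asymp|\nabla V|$. The Euclidean gradient of $U_\pm^4$ therefore has size $V^3|\nabla V|/|F'|\gtrsim A_2^3$. Now \eqref{Ueq} gives
\[
|F'|^2\,\frac{\cL(U_\pm^4)}{4U_\pm^3}=\Delta U_\pm+O\Big(\frac{R^{3\beta}|\nabla V|^2}{V^4}\Big).
\]
As $V$ and $\log R$ are harmonic, $\Delta(R^{3\beta}V^{-2})\ge2R^{3\beta}|\nabla V|^2V^{-4}$. So the first term determines the sign when $A_1$ is large.

On $\{V_-=A_2R^\beta\}$, we have $\Re\zeta\ge LR^\beta/2$. Hence, $T_0\gtrsim LR^{4\beta}$ there, while $U_-^4\lesssim A_2^4R^{4\beta}$. For $L$ large, it follows that $T_-=T_0$ near this set. Finally,
\begin{equation}\label{room}
U_-\le\Re\zeta-C_1,\qquad T_0\lesssim R^{3\beta}\Re\zeta,\qquad T_+\ge(\Re\zeta+\tfrac12LR^\beta)^4.
\end{equation}
This orders the barriers. The other inequalities in \eqref{sandwich} are immediate.
\end{proof}

In the singular case, the proof that $T_+$ is a supersolution only uses upper bounds for $|F'|$ and $|F''|$. So we may replace $\zeta$ by $\zeta+\varepsilon'$ in its definition, for small $\varepsilon'>0$. This makes $T_+$ positive at the vertex.

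\subsection{The approximate problems}
We first extend the operator to all gradients. By Appendix \ref{AppA}, $\mathsf b|_{\cN}$ extends to a locally Lipschitz function $\hat{\mathsf b}\ge0$ on $\C$, which vanishes at the cusps. If $t$ is the unit tangent of $\partial\cN$, then $\mathsf a(t,t)$ extends to a positive Lipschitz function $\mu$ on $\C$. Let $\chi_\delta$ be a cut-off function supported in $\cU$, equal to $1$ on $\cN$ outside the $\delta$-neighbourhood of the cusps. We define
\[
\cL_\delta T=\mathsf a_\delta(\nabla T):\nabla^2T-\hat{\mathsf b}(\nabla T)/T,\qquad\mathsf a_\delta=\chi_\delta\mathsf a+(1-\chi_\delta)\mu\,\mathrm{Id}.
\]
This operator is uniformly elliptic. Since $\nabla^2H_2$ is a multiple of $t\otimes t$, the translated and rotated copies of $H_2$ are still solutions. Hence, $T_\pm$ are barriers for $\cL_\delta$. As $\hat{\mathsf b}\ge0$, the function $T_-+\varepsilon$ is also a subsolution, for every $\varepsilon>0$.

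Let $D=\cD\cap\{R<R_1\}$, where $R_1$ is large in the complete case and equal to $R_0$ in the singular case. Let $\Gamma$ be the arc $\{R=R_1\}$ of $\partial D$, parametrized by Euclidean length. Choose a piecewise linear function $\psi$ on $\Gamma$ which vanishes at the endpoints. We require it to have slope between $10$ and a fixed constant up to the maximum point of $\Re\zeta$, and to decrease afterwards with the same bounds. We prescribe
\begin{equation}\label{data}
T=\varepsilon\ \text{ on }\partial D\setminus\Gamma,\qquad T=\varepsilon+(\Re\zeta-C_1)_+^4+\psi\ \text{ on }\Gamma.
\end{equation}
By \eqref{room}, these data lie between $T_-+\varepsilon$ and $T_+$ when $\varepsilon$ is small.

The method of sub- and supersolutions gives a solution $T\in C^{2,\alpha}_{\mathrm{loc}}(D)\cap C^0(\overline D)$ of $\cL_\delta T=0$ with these data and with
\[
T_-+\varepsilon\le T\le T_+.
\]
Indeed, the equation $\mathsf a_\delta(\nabla u):\nabla^2u=\hat{\mathsf b}(\nabla u)/v$, for a given $v\ge\varepsilon$, has natural growth and satisfies the comparison principle \cite[Chapters 10, 12 and 15]{GT}. Its solution increases with $v$, so one can iterate monotonically between the barriers.

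\subsection{The gradient constraint}
The next lemma is where we use that the boundary always turns in the same direction.

\begin{lemma}\label{tangency}
Let $S:\C\to\R$ be a $5$-Lipschitz function whose gradient lies in the convex cone spanned by $\kappa$ and $\kappa^2$ and has real part at most $-1$. Assume that $S$ is a $C^2$ solution of $\cL_\delta S=0$ where $\varepsilon/2<S<2\max T$. Then, $\phi=T-S\circ F$ and $\nabla\phi$ have no common zero in $D$.
\end{lemma}
\begin{proof}
First, every component $O$ of $\{\phi\ne0\}\subset\overline D$ meets $\partial D$. Suppose not. The functions $S(\cdot+c)$ are strictly decreasing in $c\in\R$, so one of them, with $c\ne0$, touches $T$ from one side on $\overline O$. The contact set is a compact subset of $O$. It is also open, by the strong maximum principle, which is impossible.

Second, $\{\phi>0\}$ is connected. It meets $\Gamma$ in an interval, because $\phi$ first increases and then decreases along $\Gamma$. By the previous step, it is enough to join to $\Gamma$, inside $\{\phi>0\}$, any point of $\partial D\setminus\Gamma$ at which $S<\varepsilon$. Since $T\ge\varepsilon$, any path along which $S$ does not increase will do. On an edge with normal $\kappa$, we move in the direction $e^{i\pi/6}$. On an edge with normal $\kappa^2$, we move in the direction $e^{-i\pi/6}$. In this way we reach either $\Gamma$ or an edge with normal $1$, possibly of length zero. From such an edge, we follow the inner normal until we reach $\Gamma$.

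Near each of its zeros, $\phi$ solves a linear elliptic equation, and $\phi\not\equiv0$ by \eqref{data}. At a common zero $z$ of $\phi$ and $\nabla\phi$, the theorem of Hartman and Wintner gives four sectors with alternating signs. We join the two positive ones inside $\{\phi>0\}$, and obtain a Jordan curve in $D$ through $z$. It encloses a component of $\{\phi<0\}$, contradicting the first step.
\end{proof}

The same proof applies to the rotations of $S$ by $\kappa$ and $\kappa^2$.

\begin{proposition}\label{admissible}
If $\delta$ is small, depending on $\varepsilon$ and $R_1$, then $T$ is an admissible solution of \eqref{PDE}.
\end{proposition}
\begin{proof}
Suppose that $\nabla T(z)$ lies on one of the three open arcs of $\partial\cN$. Then, a translated and rotated copy of $H_2$ has the same value and gradient as $T$ at $z$. This contradicts Lemma \ref{tangency}.

Suppose now that $\nabla T(z)$ is within $\delta$ of a cusp $P_*$, and let $\nu$ be its direction. Let $S=f(F\cdot\nu)$ be the solution of $\cL_\delta S=0$ with the same value and gradient as $T$ at $z$. Near the cusps, $\mathsf a_\delta(P)(P,P)$ has a positive lower bound independent of $\delta$. Therefore,
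\[
0\le f''\le C\,|f'\nu-P_*|/f.
\]
By Gronwall's inequality, $2\le f'\le4$ on the range $\varepsilon/2\le f\le2\max_D T_+$, provided that $\delta$ is small. We extend $f$ linearly outside this range, and again we contradict Lemma \ref{tangency}.

So the connected set $\nabla T(D)$ avoids $\partial\cN$ and the $\delta$-neighbourhood of the cusps. The bounded side of $\partial\cN$ lies in $\{|P|<4\}$, and $T$ is not $4$-Lipschitz by \eqref{data}. Hence, $\nabla T(D)\subset\cN$, and $\cL T=\cL_\delta T=0$.
\end{proof}

\begin{proposition}\label{existence}
There is an admissible solution with $T_-\le T\le T_+$, defined on $\cD$ in the complete case and on $\cD\cap\{R<R_0\}$ in the singular case. It extends continuously by zero to $\partial\cD$.
\end{proposition}
\begin{proof}
We let $\varepsilon\to0$, together with $R_1\to\infty$ or $\varepsilon'\to0$, and we apply Corollary \ref{compact}. Its first alternative would give an affine limit, which \eqref{sandwich} excludes.

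Let $p$ be an interior point of an edge, or a vertex in the complete case. Near $p$, and up to a rotation, $\cD$ is contained in $p+\mathcal S$. On a small ball around $p$, we compare an approximate solution with $H_m(F-p-\varepsilon)$. We decrease $m$ from infinity to a value $m_0$, depending only on the radius and on the upper bound for $T$, for which the inequality still holds on the boundary. By Lemma \ref{Hm}, no interior contact occurs. In the limit,
\begin{equation}\label{lipschitz}
T\le H_{m_0}(F-p)\le C|F-p|.
\end{equation}
At the vertex of the singular case, continuity follows from \eqref{sandwich}.
\end{proof}

\section{The Spin(7) manifolds}\label{S5}

\subsection{The smoothness along the edges}
We place an edge on the imaginary axis, and we write $F=u+iv$.

\begin{lemma}\label{edge}
Let $T$ be admissible on $\{u>0,\ |F|<2\}$ and vanish continuously on $u=0$. Assume that $3u\le T\le\Lambda$, and that $\eta\le\Lambda$ at $F=1$. Then, over $\{|v|<1\}$, the metric extends smoothly by adding one $3$-sphere for each point of the edge. Near these spheres, it has harmonic charts whose size and bounds depend only on $\Lambda$, and $F$ is uniformly Lipschitz in them.
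\end{lemma}
\begin{proof}
As in \eqref{lipschitz}, we have $T\le Cu$ for $|F|\le3/2$. We claim that $T/u\to3$ as $u\to0$, uniformly for $|v|\le1$ and for all such solutions. Otherwise, there are solutions $T_j$ and a point $p$ of the edge for which
\[
K=\limsup_{j\to\infty,\ F\to p}T_j/u\in(3,\infty).
\]
We rescale by $u$ around points realizing $K$. The upper relaxed limit of the rescaled solutions is a viscosity subsolution, and $Ku$ touches it from above at an interior point. This is impossible, since $\cL(Ku)<0$. Corollary \ref{compact}, applied at scale $u$, now shows that $\nabla T\to3$. In other words, $w\to1$ uniformly.

Next, we control $x=\sqrt{h\eta}$. We apply Proposition \ref{interior} with $r_0\asymp1$. Interpolating between $|\xi|\le1$ and \eqref{tauest} with $j=2$, we get
\[
|\nabla\xi|_{\hat g}\lesssim\eta\,(\eta^{-1/2}+T^{1/2}).
\]
Near $w=1$, the first equation in \eqref{CR} reads $\tau_{\bar z}=-\frac i2(\eta+O(1))(\log T)_{\bar z}$. Since $x^2=2\eta\sqrt T$, it follows that
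\begin{equation}\label{xest}
|\nabla\log x|_{\hat g}\lesssim\eta^{-1/2}+T^{1/2}.
\end{equation}
Moreover, \eqref{potentials} gives
\begin{equation}\label{chart}
dv=2\Im A+O(|A|/\eta),\qquad\eta\,dT=6\Re A+O(|A|/\eta).
\end{equation}
So the $\hat g$-length along a line $v=\mathrm{const}$ is comparable to the change in $\log T$. Integrating \eqref{xest} along such lines, we first obtain $\eta\gtrsim T^{-1/4}$. Integrating again, we see that $\log x$ has bounded oscillation on them. At a fixed distance from the edge, $\eta$ is bounded by Proposition \ref{interior}. Hence, $x\asymp1$ and $\eta\asymp1/h$.

We now use $(h,v)$ as coordinates. In them, $\hat g\asymp h^{-2}(dh^2+dv^2)$, so that $|\partial x|\lesssim h^{-1/2}$. The metric on the orbits is
\[
\frac{h^2}{x^2}\sum(\Re a_i+\xi\Im a_i)^2+x^2\sum(\Im a_i)^2.
\]
We identify an orbit with $S^3\times S^3$ through $(q_0\bar q_2,q_1\bar q_2)$, and we denote the two unit round metrics by $g_1$ and $g_2$. Using \eqref{chart}, we find
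\[
g=\frac4{9x^2}(dh^2+h^2g_1)+\frac{16}{x^6}dv^2+\frac{x^2}3g_2+O(h).
\]
We regard $h$ as the radius in $\R^4$. By \eqref{tauest}, the second derivatives of the error are $O(h^{-2})$, so its first derivatives are $O(h^{-1/2})$. Thus, $g$ is of class $C^{0,1/2}\cap W^{1,2}$ on an open subset of $\R^4\times\R\times S^3$, with uniform bounds. Lemma \ref{rem1} and elliptic regularity give the charts. The last assertion follows from $|dF|\le2\lambda^3|\vartheta_0|$ and $\lambda\asymp x$.
\end{proof}

\subsection{The smoothness at the vertices}

\begin{lemma}\label{vertex}
In the complete case, the metric extends smoothly over each vertex by adding a fixed point.
\end{lemma}
\begin{proof}
We identify a neighbourhood of the vertex with a neighbourhood of $0$ in $\mathcal S$. Let $m_*$ be the infimum of those $m>2$ for which $T\le H_m$ near $0$. It is finite by \eqref{lipschitz}.

Suppose that $m_*>2$. The upper relaxed limit of $T(cF)/c$, as $c\to0$, is then at most $H_{m_*}$, with equality at some point of the unit circle. By \eqref{lipschitz}, applied to the rescaled solutions, this limit vanishes on the sides of $\mathcal S$, where $H_{m_*}$ is positive. So the contact point is interior, and this contradicts $\cL H_{m_*}<0$. Therefore, $m_*=2$. As $T\ge T_0\ge H_2$, we conclude that $T(cF)/c\to H_2$.

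By Corollary \ref{compact}, the convergence is smooth on compact subsets of $\mathcal S$. Lemma \ref{edge} gives uniform charts along the sides. Hence, the rescaled annuli around the vertex converge smoothly to the annuli of flat $\R^8$. Patching these identifications, we obtain a punctured ball on which $g$ is uniformly equivalent to the Euclidean metric and $|\Rm|=o(|x|^{-2})$. Now Lemma \ref{rem2} applies.
\end{proof}

Thus, the solution of Proposition \ref{existence} defines a smooth $\Spin(7)$ manifold $M$ with an action of $\Sp(1)^3$. Its orbit space is $\overline\cD$ in the complete case, and $\overline\cD\cap\{0<R<R_0\}$ in the singular case.

\subsection{Asymptotic geometry}

\begin{proposition}\label{cone}
In the complete case, $M$ is complete, and its tangent cone at infinity is $\R\times\mathbf C$. In the singular case, the completion of the end $R\to0$ adds a single point, and the tangent cone there is $\R\times\mathbf C$.
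\end{proposition}
\begin{proof}
Take points going to the end with $\Re\zeta/R^\beta\to\infty$, and rescale both $\zeta$ and $U$ by the value of $\Re\zeta$ at these points. The corresponding scale for $F$ is $R^{3\beta}\Re\zeta$. By \eqref{sandwich}, Corollary \ref{compact} applies with
\[
\Lambda_j=(\Re\zeta/R^\beta)^3\to\infty.
\]
The limit of $U$ is harmonic on a half-plane, and it lies between $c_-\Re\zeta$ and $c_+\Re\zeta$. So it is a positive multiple of $\Re\zeta$. In particular, $w\to0$, and the rescaled metrics converge smoothly to the regular part of $\R\times\mathbf C$.

It follows that, for some large $L_1$, the following holds on the part $\{\Re\zeta\ge L_1R^\beta\}$ of the end: $|w|$ is small, $g_B\asymp|d\zeta|^2$, and the orbits have diameter $\asymp\Re\zeta$.

Now take a point of the end with $\Re\zeta\le L_1R^\beta$, and divide $F$ and $T$ by $R^{4\beta}$. This divides lengths by $R^\beta$. The point then lies in a half-disc of fixed size, centred on an edge, which contains no vertex and reaches the previous region. On this half-disc, $T$ is bounded by \eqref{sandwich}. Lemma \ref{edge} and Corollary \ref{compact} give uniform charts there. Scaling back, we find that $|d\zeta|_g\lesssim1$, that the orbit has diameter $O(R^\beta)$, and that it lies at distance $O(R^\beta)$ from the previous region.

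Hence, $\zeta$ is Lipschitz on the end, and $\{c\le R\le2c\}$ has diameter $O(c)$. This gives completeness in the first case. In the second case, it shows that the completion adds one point, whose distance function is comparable to $R$.

It remains to prove that the rescaled distances converge to those of $\R\times\mathbf C$. We have shown that the rescaled metrics converge away from the singular line, and that the rest is uniformly close to that region. So we only need to exclude shortcuts near the line. Since the spaces are length spaces, it is enough to do so near a point of the line other than the apex. There, balls of a definite size are relatively compact in the rescaled $M$.

Fix a point $p$ off the line in such a ball, and cover the $\epsilon$-tube around the line by $O(1/\epsilon)$ balls of radius $O(\epsilon)$. By Bishop's inequality, the points reached from $p$ by a minimizing geodesic through one of these balls have volume $O(\epsilon^7)$. The total is $O(\epsilon^6)$. So, for small $\epsilon$, every point is close to one which is joined to $p$ by a minimizing geodesic avoiding the tube. The length of this geodesic is controlled by the smooth convergence.
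\end{proof}

\begin{proposition}\label{holonomy}
In both cases, $M$ has holonomy $\Spin(7)$.
\end{proposition}
\begin{proof}
We work on the principal part, which is simply connected. Its rescalings converge smoothly to the regular part of $\R\times\mathbf C$, so a limit of conjugates of the holonomy algebra contains $\mathfrak g_2$. As $\mathfrak g_2$ is simple and maximal in $\mathfrak{spin}(7)$, the holonomy is $\mathrm G_2$ or $\Spin(7)$.

In the first case, there is a parallel vector field $X$, unique up to scale. It is invariant under $\Sp(1)^3$. The orbits have no invariant vector fields, so $X$ is tangent to the base. The Lie derivative of $\Phi$ along $X$ vanishes, and the formula for $\Phi$ in Proposition \ref{reduction} shows that $dT(X)=0$ and that $dF(X)$ is a non-zero constant. Thus, $\nabla T$ is everywhere parallel to a fixed line. However, at the end, $\nabla T$ is asymptotically parallel to the Euclidean gradient of $\Re\zeta$, which turns by $2\pi k/3$.
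\end{proof}

\subsection{The main theorems}
Let $M_1=\R^8$. For $k\ge2$, let $M_k$ be the interior of the linear plumbing of $k-1$ copies of the negative spinor bundle of $S^4$. In particular, $M_2$ is the manifold underlying the Bryant--Salamon $\Spin(7)$ metric.

\begin{theorem}[Complete case]\label{ThmA}
Let $1\le k\le4$. For every choice of $\ell_1,\dots,\ell_{k-1}>0$, the manifold $M_k$ carries a complete $\Sp(1)^3$-invariant metric with holonomy $\Spin(7)$, whose orbit space is the polygon $\overline\cD$. It has Euclidean volume growth, and its unique tangent cone at infinity is $\R\times\mathbf C$. Each homothety class contains the metrics of at most countably many parameter values.
\end{theorem}
\begin{proof}
The holonomy and the tangent cone are given by Propositions \ref{holonomy} and \ref{cone}. The volume growth follows from the smooth convergence to the regular part of the cone.

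Each bounded edge of $\cD$ is the orbit space of a $4$-sphere, and consecutive spheres meet transversely at a fixed point. The normal bundle of each sphere has an equivariant clutching map, so it is determined by the isotropy representations at the poles. These are the representations of the spinor bundle, because three consecutive edges collapse the three different factors of $\Sp(1)^3$. Outside a neighbourhood of the bounded edges and the vertices, $\overline\cD$ is the product of an interval and a ray. The vector field along the ray can be chosen to lift smoothly to $M$. Hence, $M$ is diffeomorphic to a regular neighbourhood of the chain of spheres, or of the fixed point when $k=1$. This is $M_k$.

Finally, consider a homothety between two of these metrics which is equivariant up to an automorphism of $\Sp(1)^3$. It preserves $\Phi$ up to scale. So, up to a Euclidean motion of the $F$-plane, it multiplies $F$ and $T$ by the same constant. By \eqref{sandwich}, $T$ grows like $|F|^{4/(1+3\beta)}$ with a normalized coefficient. Since $\beta\ne1$, the constant is $1$, and the two polygons are congruent. The last assertion follows because there are only countably many conjugacy classes of homomorphisms from $\Sp(1)^3$ to the isometry group of a given metric.
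\end{proof}

\begin{theorem}[Singular case]\label{ThmB}
Let $k\ge5$. Let $N=S^3\times S^4$ if $k$ is divisible by $3$, and let $N=S^7$ otherwise. There is an $\Sp(1)^3$-invariant metric with holonomy $\Spin(7)$ on $(0,R_0)\times N$, whose completion at $0$ adds a single point. The unique tangent cone at this isolated singular point is $\R\times\mathbf C$.
\end{theorem}
\begin{proof}
By Propositions \ref{cone} and \ref{holonomy}, we only have to identify the level sets of $R$. They are obtained from $[0,1]\times S^3\times S^3$ by collapsing the factors of $\Sp(1)^3$ with indices $0$ and $k$ modulo $3$ at the two ends. The result is $S^4\times S^3$ if these indices agree, and the join of two $3$-spheres if they do not.
\end{proof}

\begin{remark}
At distance $R$ along the singular line, the cone $\mathbf C$ is resolved at the scale $R^{2k/9}$. This is small compared with $R$ at infinity when $k\le4$, and near the origin when $k\ge5$, which explains the two cases. We make no claim about the uniqueness of the solution on a given polygon.
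\end{remark}

\appendix
\section{}\label{AppA}

We first linearize the map $P\mapsto Y$. Write $Z=\varrho e^{i\theta}$, and consider a variation $\dot Z=e^{i\theta}(p+iq)$. Then,
\[
e^{-i\theta}\dot P=p-\frac{2q}\varrho\sin3\theta+iq\Big(1-\frac2\varrho\cos3\theta\Big),
\]
and
\[
\mathsf a(\dot P,\dot P)=\dot Y\cdot\dot P=p^2+q^2\Big(1-\frac4{\varrho^2}\Big).
\]
This proves the ellipticity and the behaviour of $\mathsf a$ at infinity. Taking $\dot P=P$, we find
\[
\mathsf a(P,P)=1+\frac{\varrho(\varrho^2-4)}{\varrho-2\cos3\theta}\ge1.
\]
On $\cN$, near the cusp $3$, we have $|\theta|\lesssim\varrho-2$. Therefore, $|p|\lesssim|\dot P|$ there, and $\mathsf b$ is Lipschitz on $\cN$ up to the cusps. Along $\partial\cN$, in the notation of Lemma \ref{Hm},
\[
\mathsf a(t,t)=\frac3{1+8\cos^2\psi}.
\]
This is smooth on each closed arc and symmetric at the cusps, so it is Lipschitz on $\partial\cN$.

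Next, we rewrite \eqref{PDE} as a first order system. Let $z$ be a conformal coordinate for $g_B$, so that $A=\alpha\,dz$, and let $\nu=3|\alpha|^2/(8T)$. Differentiating \eqref{potentials}, and using $d\sigma=3h\,\mathrm{vol}_B$, we get
\[
(w\alpha)_{\bar z}+\overline{(w^2\alpha)_{\bar z}}=0,\qquad\alpha_{\bar z}+\overline{(w^3\alpha)_{\bar z}}=\nu(1-|w|^2)^3.
\]
For $|w|<1$, this real linear system has the unique solution
\[
\alpha_{\bar z}=\nu(1-3|w|^2+2\bar w^3),\qquad\alpha w_{\bar z}=\nu(1-|w|^2)(\bar w^2-w).
\]
Since $2T_z=(1-w^3)\alpha$, we conclude that
\begin{equation}\label{CR}
\begin{aligned}
w_{\bar z}&=\frac{3(1-|w|^2)(\bar w^2-w)}{4(1-\bar w^3)}\,(\log T)_{\bar z},\\
\Delta_{\hat g}\log T&=\Psi(w):=\frac{9(1-|w|^2)^2(1+|w|^2)}{4|1-w^3|^2}-\frac52.
\end{aligned}
\end{equation}

\section{}\label{AppB}

We prove Proposition \ref{interior}. All norms are taken with respect to $\hat g$. On the ideal triangle, we have $|1-w^3|\asymp1/\eta$. Hence, $\Psi$ is bounded and $|\nabla\Psi|\lesssim\eta|\nabla w|$. The forms $d\log T$ and $*d\log T$ are an orthonormal coframe with bounded connection form, so the curvature of $\hat g$ is $O(1+\eta|\nabla w|)$. In the coordinate $\tau$, the first equation of \eqref{CR} has the form $\bar\partial\tau=f(\tau)$, where the $j$-th derivatives of $f$ are $O(\eta^{1-j})$.

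Let $\hat d$ be the distance to the boundary of the domain. We claim that
\begin{equation}\label{claim}
E:=\eta^2|\nabla w|\le C(\eta+1/\hat d).
\end{equation}
It is enough to prove this on relatively compact subdomains, where the ratio $E/(\eta+1/\hat d)$ attains its maximum. Suppose that these maxima are unbounded along a sequence of solutions and subdomains. We multiply lengths by the value of $E$ at the maximum point, so that the boundary moves to infinity.

Since $|\nabla\eta|\lesssim E$ and $\eta\ge1$, Gronwall's inequality shows that the rescaled $E$ is bounded on balls of any fixed radius. The rescaled curvature and the right-hand side of the $\bar\partial$-equation tend to zero. After pulling back by the exponential map, we obtain in $C^1_{\mathrm{loc}}$ a non-constant entire holomorphic function. If $\eta$ stays bounded at the base point, it is the limit of $w$, and so it is bounded. Otherwise, it is the limit of $\tau$ minus its value at the base point, and so it has bounded real part. Both cases contradict Liouville's theorem, and \eqref{claim} follows.

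By \eqref{potentials}, the Euclidean length element and the length element $d\hat s$ of $\hat g$ satisfy
\begin{equation}\label{lengths}
|w|\,T\,d\hat s\lesssim|dF|\lesssim T\eta\,d\hat s.
\end{equation}
Assume that $\hat d=\hat d(z)\le1$, and follow a shortest path from $z$ to the boundary. Along it, $T\asymp T(z)$, and \eqref{claim} gives
\[
\eta\lesssim\eta(z)+\log\frac{\hat d}{\hat d-\hat s}.
\]
Integrating \eqref{lengths}, we get $r_0\lesssim T(z)\eta(z)\hat d$. Thus, $\hat d\gtrsim\rho$ in every case.

On a ball of radius $\asymp\rho$ around $z$, inequality \eqref{claim} now shows that $\eta\asymp\eta(z)$, and it gives \eqref{tauest} for $j=1$. The cases $j\ge2$ follow by elliptic regularity for \eqref{CR}. Finally, $|\nabla\log\eta|\lesssim1+T/r_0$, and the first inequality in \eqref{lengths} turns this into the bound for the Euclidean gradient. \qed

\begin{thebibliography}{99}
\bibitem{AMV} M. Atiyah, J. Maldacena and C. Vafa, \emph{An M-theory flop as a large $N$ duality}, J. Math. Phys. 42 (2001).
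\bibitem{AW} M. Atiyah and E. Witten, \emph{M-theory dynamics on a manifold of $G_2$ holonomy}, Adv. Theor. Math. Phys. 6 (2002).
\bibitem{BKN} S. Bando, A. Kasue and H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. 97 (1989).
\bibitem{BS} R. Bryant and S. Salamon, \emph{On the construction of some complete metrics with exceptional holonomy}, Duke Math. J. 58 (1989).
\bibitem{CC} J. Cheeger and T. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).
\bibitem{CCR} S.-K. Chiu, R. Conlon and F. Rochon, \emph{New examples of affine Calabi--Yau $3$-folds with maximal volume growth}, arXiv:2604.13198.
\bibitem{CR} R. Conlon and F. Rochon, \emph{New examples of complete Calabi--Yau metrics on $\C^n$ for $n\ge3$}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).
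\bibitem{CGLP} M. Cveti\v c, G. Gibbons, H. L\"u and C. Pope, \emph{New complete noncompact $\Spin(7)$ manifolds}, Nuclear Phys. B 620 (2002).
\bibitem{Fos} L. Foscolo, \emph{Complete noncompact $\Spin(7)$ manifolds from self-dual Einstein $4$-orbifolds}, Geom. Topol. 25 (2021).
\bibitem{FH} L. Foscolo and M. Haskins, \emph{New $G_2$-holonomy cones and exotic nearly K\"ahler structures on $S^6$ and $S^3\times S^3$}, Ann. of Math. 185 (2017).
\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.
\bibitem{HW} P. Hartman and A. Wintner, \emph{On the local behavior of solutions of non-parabolic partial differential equations}, Amer. J. Math. 75 (1953).
\bibitem{Joy} D. Joyce, \emph{Compact manifolds with special holonomy}, Oxford University Press, 2000.
\bibitem{Leh} F. Lehmann, \emph{Geometric transitions with $\Spin(7)$ holonomy via a dynamical system}, Comm. Math. Phys. 394 (2022).
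\bibitem{Li} Y. Li, \emph{A new complete Calabi--Yau metric on $\C^3$}, Invent. Math. 217 (2019).
\bibitem{MS} T. B. Madsen and A. Swann, \emph{Closed forms and multi-moment maps}, Geom. Dedicata 165 (2013).
\bibitem{Rad} T. Rad\'o, \emph{On the problem of Plateau}, Springer, 1933.
\bibitem{Sze} G. Sz\'ekelyhidi, \emph{Degenerations of $\C^n$ and Calabi--Yau metrics}, Duke Math. J. 168 (2019).
\end{thebibliography}
\end{document}
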